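\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fP}{\mathfrak{P}}
\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{defn}[theorem]{\indent Definition}
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{prop}[theorem]{\indent Proposition}
\numberwithin{equation}{section}

\title{Groups with parametric dimension one\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Abstract. Chu, Hu, Kang and Zhang, and also Ledet, found the
finite groups $G$ for which a single parameter describes the
$G$-torsors over all extensions of a field $K$. We show that no new
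group appears if one asks only for the torsors over $K$ itself, and
allows finitely many curves of any genus as parameter spaces. Here $K$
is any infinite finitely generated field, or any function field in at
least two variables over an arbitrary field. There is no restriction
on the characteristic of $K$ or on the order of $G$.

\section{Introduction}

Let $K$ be a field of characteristic $p\ge0$ and let $G$ be a finite
group. The essential dimension $\ed_K(G)$ of Buhler and Reichstein
\cite{BR} counts the parameters needed to describe the $G$-torsors over
all fields containing $K$. Denote by $\mathcal L(K)$ the class of finite
groups isomorphic to one of the following:

(i) a subgroup of the affine group $\{x\mapsto ax+b: a\in K^\times,\ b\in K\}$;

(ii) $\Z/n\Z$ or $D_n$, where $n$ is odd, $p\nmid n$ and
$\zeta_n+\zeta_n^{-1}\in K$;

(iii) $SL_2(\F_q)$, where $p=2$ and $\F_q\subset K$.

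\begin{theorem}\label{t1.1}
{\rm (Chu, Hu, Kang and Zhang \cite{CHKZ}; Ledet \cite{Le})} If $K$ is
infinite, then $\ed_K(G)\le1$ if and only if $G\in\mathcal L(K)$.
\end{theorem}

The list is arranged differently in \cite{CHKZ}. In (i) we allow
multipliers of even order, as in $\F_5\rtimes\F_5^\times$ for $p=5$. This
agrees with Ledet's criterion, which asks for an embedding in $GL_2(K)$
containing no nontrivial scalar.

The \emph{parametric dimension} $\pd_K(G)$ of K\"onig and Neftin
\cite{KN1} is the least $d$ such that finitely many families of
$G$-torsors, each of dimension $\le d$, specialize to all $G$-torsors
over $K$ itself (see Definition \ref{d2.1}). One has
$\pd_K(G)\le\ed_K(G)$. The proof of Theorem \ref{t1.1} rests on
L\"uroth's Theorem, and gives no lower bound for $\pd_K(G)$.

Over number fields, one-parameter descriptions were excluded for many
groups in \cite{KL1,KLN,KN1,KN2}, for instance for the groups with a
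noncyclic abelian subgroup. Further results in \cite{KL2} depend on the
$abc$ conjecture. K\"onig and Neftin showed that local arguments cannot
exclude the cyclic groups of odd prime order, and conjectured that
$\pd_\Q(G)=1$ only for $\Z/2\Z$, $\Z/3\Z$ and $S_3$
\cite[Appendix]{KN2}. In characteristic zero, D\`ebes, K\"onig, Legrand
and Neftin \cite{DKLN} proved that a single polynomial over $k(T)$ is
generic if it is parametric over both $k(U)$ and $\bar k((V))(U)$.

We will show that the list of Theorem \ref{t1.1} already follows from
the hypothesis $\pd_K(G)\le 1$, in every characteristic.

\begin{theorem}\label{t1.2}
Let $K$ be a global field, or a finite extension of $k(s)$ where $k$ is
a Hilbertian field. For every finite group $G$,
\[
\pd_K(G)\le1\iff \ed_K(G)\le1\iff G\in\mathcal L(K).
\]
In particular, this holds for every infinite finitely generated field,
and for every finitely generated extension of transcendence degree
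$\ge2$ of an arbitrary field.
\end{theorem}

Call $G$ \emph{critical} if $G\notin\mathcal L(K)$ while all its proper
subgroups belong to $\mathcal L(K)$. Theorem \ref{t1.2} is a consequence
of the next five theorems.

\begin{theorem}\label{t1.3}
A critical group $G$ is of one of the following types.

{\rm (I)} $G$ is metacyclic and has a normal subgroup of prime order
$\ell\ne p$.

{\rm (II)} $p>0$, and $G$ is $\Z/p^2\Z$ or the nonabelian group of order
$p^3$ and exponent $p$.

{\rm (III)} $p>0$, and $G=A\rtimes\langle h\rangle$ where $A$ is a
noncyclic elementary abelian $p$-group and $h\ne1$ has order prime to $p$.
\end{theorem}

We call $G$ \emph{exceptional} if $G=\Z/4\Z$ with $p=2$, or $G=\Z/6\Z$
with $p\in\{2,3\}$.

\begin{theorem}\label{t1.4}
If $K$ is a finite extension of $k(s)$ with $k$ Hilbertian, and $G$ is
critical, then $\pd_K(G)\ge2$.
\end{theorem}

\begin{theorem}\label{t1.5}
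If $K$ is a global field and $G$ is a non-exceptional critical group of
type {\rm (I)}, then $\pd_K(G)\ge2$.
\end{theorem}

\begin{theorem}\label{t1.6}
If $K$ is a global field and $G$ is a non-exceptional critical group of
type {\rm (II)} or {\rm (III)}, then $\pd_K(G)\ge2$.
\end{theorem}

\begin{theorem}\label{t1.7}
If $K$ is a global field and $G$ is exceptional, then $\pd_K(G)\ge2$.
\end{theorem}

For an infinite field $F$ we have $\mathcal L(F(s,t))=\mathcal L(F)$, so
Theorem \ref{t1.2} for $F(s,t)$ contains Theorem \ref{t1.1} for $F$. Two
variables are necessary: by Tsen's Theorem, the action of $A_5$ on
$\mathbb P^1$ gives $\pd_{\mathbb C(t)}(A_5)\le1$. The case $K=\Q$ is the
conjecture quoted above. As other applications, the groups with
$\pd_{\F_2(t)}(G)\le1$ are $\Z/3\Z$, $S_3$ and the elementary abelian
$2$-groups, and $\pd_K(\Z/p^2\Z)=2$ for every global field of
characteristic $p$.

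Several ideas are taken from earlier work. The local obstruction in
Lemma \ref{l2.4} is that of \cite{KLN,KN2}. Residue symbols at ramified
primes are used as in Heath-Brown's work \cite{HB}. The preprint
\cite{Q} uses them to prove that almost all quadratic twists of a
hyperelliptic curve over a number field have only Weierstrass rational
points; this is the closest result to Proposition \ref{p6.4}. The jet
method of Section 3 goes back to Grauert and Samuel, and we use it in
the form of \cite{BV}. Changing a Selmer group by means of auxiliary
places, as in Section 8, is an idea of Mazur and Rubin \cite{MR}.

Section 2 contains definitions and local facts, and Section 3 a height
inequality. Theorems \ref{t1.3}--\ref{t1.7} are proved in Sections 4--8,
and the deduction of Theorem \ref{t1.2} is in Section 4.

Standing notation. $K^s$ is a separable closure of $K$, and
$\Gamma_K=\Gal(K^s/K)$. Homomorphisms and cocycles on $\Gamma_K$ are
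continuous, and $K_\rho$ is the fixed field of $\ker\rho$. The
decomposition and inertia groups at a place $v$ are $\Gamma_v$ and $I_v$.
We write $\wp(x)=x^p-x$. The dihedral group $D_n$ has order $2n$, and
$\zeta_n$ is a primitive $n$-th root of unity. A \emph{$G$-curve} is a
smooth, projective, geometrically connected curve over $K$ with a
faithful action of $G$.

\section{Preliminaries}

Let a finite \'etale $K$-group $H$ act on a quasi-projective $K$-scheme
$Z$, and let $\rho\in Z^1(\Gamma_K,H)$. A \emph{$\rho$-point} of $Z$ is a
point $z\in Z(K^s)$ with $\rho(\sigma)\cdot\sigma z=z$ for all
$\sigma\in\Gamma_K$, that is, a $K$-point of the twist $Z_\rho$. A point
is \emph{free} if its stabilizer in $H$ is trivial. There is a free
$\rho$-point if and only if the torsor defined by $\rho$ is a fibre of
$Z\to Z/H$ over a $K$-point.

\begin{defn}\label{d2.1}\rm
$\pd_K(G)$ is the least dimension of a quasi-projective $K$-scheme, not
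necessarily connected, which has a free $G$-action and a $\rho$-point for
every homomorphism $\rho:\Gamma_K\to G$.
\end{defn}

Clearly $\pd_K(H)\le\pd_K(G)$ for $H\subset G$. If $K$ is infinite, then
$\pd_K(G)\le\ed_K(G)$, because the $K$-points are dense in every twist of
a linear representation.

A finite purely inseparable extension of $K$ changes neither $\Gamma_K$
nor $\mathcal L(K)$, and does not increase $\pd_K(G)$. We will make such
extensions freely. So we may assume that $K$ is global, or that $K=k(C)$
for a smooth projective geometrically connected curve $C$ over a
Hilbertian field $k$. In the second case a \emph{place} is a closed point
of $C$.

Let $L/K$ be a finite Galois extension. Infinitely many places split
completely in $L$, by Euclid's argument applied to the values of a
defining polynomial. Each element of $\Gal(L/K)$ lies in a decomposition
group at infinitely many places, by Chebotarev's Theorem or by Hilbert
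irreducibility over $k$.

Let $A$ be an abelian normal subgroup of $G$, and $\rho:\Gamma_K\to G$.
Conjugation makes $A$ a Galois module $A_\rho$. For
$\alpha\in Z^1(\Gamma_K,A_\rho)$ the product $\alpha\rho$ is a
homomorphism, which we call a \emph{modification of $\rho$ along $A$}.
The $\alpha\rho$-points of $Z$ are the $\alpha$-points of $Z_\rho$.

\begin{lemma}\label{l2.2}
Suppose that $A$ is killed by a prime $\ell$. Let $L/K$ be a finite
Galois extension which splits $A_\rho$, and contains $\zeta_\ell$ if
$\ell\ne p$. Let $S$ be a finite set of places, and let $v\notin S$ split
completely in $L$. Then every class in $H^1(K_v,A_\rho)$ comes from a
global class which is trivial on $S$.
\end{lemma}

\begin{proof}
By Kummer or Artin--Schreier theory and weak approximation, there is a
class over $L$ with the given component at one place above $v$, and
trivial at all other places above $S\cup\{v\}$. Take its corestriction.
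\end{proof}

\begin{lemma}\label{l2.3}
Suppose that $G\ne1$ and $\pd_K(G)\le1$. After a purely inseparable
extension, there are $G$-curves $X_1,\dots,X_m$ and a finite Galois
extension $K_1/K$ such that

{\rm (1)} all non-free geometric points of the $X_i$ are $K_1$-rational;

{\rm (2)} if $\rho(\Gamma_{K_1})=G$, then some $X_i$ has a free $\rho$-point.
\end{lemma}

\begin{proof}
Take $Z$ as in Definition \ref{d2.1}. The closure of $Z(K^s)$ is the
union of a finite set and a smooth $G$-stable curve $Z^\circ$, possibly
empty. Choose $K_1$ so that $\Gamma_{K_1}$ fixes this finite set pointwise
and preserves each geometric component of $Z^\circ$. If
$\rho(\Gamma_{K_1})=G$, a $\rho$-point lies on $Z^\circ$. Its component is
stable under $G$, and therefore under $\Gamma_K$. Let the $X_i$ be the
smooth completions of the components stable under both groups. They are
defined over a purely inseparable extension. To obtain (1), make a
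further such extension and enlarge $K_1$.
\end{proof}

We call $\rho$ \emph{full} if $\rho(\Gamma_{K_1})=G$. We are free to
enlarge $K_1$. A finite place $v$ is \emph{good} if it is unramified in
$K_1$, the curves under consideration have smooth projective models with
$G$-action at $v$, and reduction is a bijection on non-free geometric
points. Almost all places are good.

\begin{lemma}\label{l2.4}
Let $x$ be a $\rho$-point of $X_i$, and let $\rho$ be ramified at a good
place $v$. Then $x$ has the same reduction as a non-free point $P$ with
$\rho(\sigma)\cdot\sigma P=P$ for all $\sigma\in\Gamma_v$. Thus $P$ is
fixed by $\rho(I_v)$, and by $\rho(\Gamma_v)$ if $v$ splits completely in
$K_1$.
\end{lemma}

\begin{proof}
The reduction of $x$ is fixed by $\rho(I_v)\ne1$, so it lifts to a unique
non-free point $P$. The identity holds after reduction, and hence for $P$.
\end{proof}

\section{Theorems of Faltings and Buium--Voloch}

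In this section $K$ is a global field. Suppose first that $p>0$. Fix a
separating element $s\in K$, and extend $\partial=d/ds$ to $K^s$. For a
curve $X\subset\mathbb P^r$, the first jet scheme $X^1\to X$ is a torsor
under the tangent bundle, and its class is the Kodaira--Spencer class.
A point $x\in X(K^s)$ with affine coordinates $(x_j)$ lifts to the point
$\nabla x=(x_j,\partial x_j)$ of $X^1$.

\begin{theorem}\label{t3.1}
{\rm (\cite[Proposition 1]{BV})} If $X$ is smooth and projective of genus
$\ge2$ with nonzero Kodaira--Spencer class, then $X^1$ is affine.
\end{theorem}

At a place $w$ of $K(x)$, choose a standard chart in which the $x_j$ are
integral, and let $m_w\ge0$ be the largest pole order of the
$\partial x_j$. Put
\[
\delta(x)=[K(x):K]^{-1}\sum_w m_w\deg w .
\]
The poles of $\partial$ on the integers at $w$ are bounded by the
different and the divisor of $ds$. Hence $\delta(x)$ is bounded by a linear
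function of the degree of the discriminant of $K(x)/K$. Write ${\rm ht}$
for the normalized Weil height.

\begin{lemma}\label{l3.2}
Let $H$ be a finite \'etale group and $X$ an $H$-curve of genus $\ge2$.
There are a constant $c$, a finite separable extension $K'/K$, and finitely
many $H$-curves $X'$ with iterated Frobenius morphisms $X'\to X$, with the
following property. Every $x\in X(K^s)$ not defined over
$K'\overline{\F}_p$ is the image of a point $x'\in X'(K^s)$, for some
$X'$, such that
\begin{equation}\label{e3.1}
{\rm ht}(x')\le c\,(\delta(x')+1).
\end{equation}
If $x$ is a free $\rho$-point, so is $x'$.
\end{lemma}

\begin{proof}
Step 1. If the Kodaira--Spencer class vanishes, then $X^1\to X$ has a
section, which is unique because $X$ has no nonzero vector field. Call $x$
horizontal if $\nabla x$ lies on this section. Its complement is the
punctured cone over the canonical model of $X$. By this and Theorem
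\ref{t3.1}, in all cases finitely many regular functions $\varphi_i$ on
$X^1$ immerse the non-horizontal locus in an affine space. In each chart
they are polynomials in the $x_j$ and $\partial x_j$, so
${\rm ht}(\varphi_i(\nabla x))\ll\delta(x)+1$. Since $X^1\to X$ is a
morphism, (\ref{e3.1}) holds for all non-horizontal $x$.

Step 2. If the section exists, it is an $H$-invariant lift of $\partial$
to $\mathcal O_X$. The $p$-th power of this lift is a vector field, hence
zero. So $X$ descends with its action to $K^p$. In other words, $X$ is the
Frobenius twist of an $H$-curve $X'$, and the horizontal points are the
images of $X'(K^s)$. Repeat with $X'$. If the process stops, we are done.

Otherwise the moduli point of $X$ is algebraic over $\F_p$, so $X$ becomes
constant over a finite Galois extension $K'$. By uniqueness of descent,
all the successive curves are $K'/K$-forms of the finitely many conjugates
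of this constant curve. Its automorphism group is finite, so only finitely
many $H$-curves occur. A point which is horizontal at every stage has
coordinates in $\bigcap_n(K^s)^{p^n}=\overline{\F}_p$ on the constant
curve.

The last assertion holds because Frobenius is equivariant and injective on
points.
\end{proof}

We call the curves $X'$ the \emph{descendants} of $X$.

Let $A$ be a finite Galois module. If $K$ is a number field, a subset of
$H^1(K,A)$ is called \emph{sparse} if it is finite. If $p>0$, it is called
sparse if, for some $c$, it contains $O(N^c)$ torsors with discriminant of
degree $\le N$.

\begin{lemma}\label{l3.3}
Let $X$ be an $A$-curve of genus $\ge2$. Suppose that $X/A$ has genus
$\ge2$, or that it has genus $1$ and $p>0$. Then the classes $\alpha$ for
which $X$ has a free $\alpha$-point form a sparse set.
\end{lemma}

\begin{proof}
The class is determined by the image of the point in $(X/A)(K)$. For a
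number field this set is finite by Faltings' Theorem \cite{Fa}. Let $p>0$.
Only finitely many classes split over $K'\overline{\F}_p$. By Lemma
\ref{l3.2}, any other class with discriminant of degree $\le N$ comes from
a $K$-point of height $O(N)$ on some $X'/A$. By the Mordell--Weil Theorem
there are $O(N^c)$ such points.
\end{proof}

\section{Proof of Theorem \ref{t1.3} and Theorem \ref{t1.2}}

\begin{proof}[\indent Proof of Theorem \ref{t1.3}]
In a group of $\mathcal L(K)$, the Sylow $p$-subgroups are elementary
abelian, the other Sylow subgroups are cyclic, and every element has order
$p$ or order prime to $p$.

First, $G$ is solvable. If $p\ne2$, then $G$ is a $2$-group or has cyclic
Sylow $2$-subgroups, so this follows from Burnside's transfer theorem and
the Feit--Thompson Theorem. Suppose that $p=2$ and $G$ is not solvable.
Every element has order $2$ or odd order, and a nonsolvable group with this
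property is $SL_2(\F_q)$ with $q$ even \cite{Bu,BSW}. Its cyclic subgroup
of order $q+1$ lies in $\mathcal L(K)$, so $K$ contains
$\F_2(\zeta_{q+1}+\zeta_{q+1}^{-1})=\F_q$ \cite[Lemma 8.1]{CHKZ}. Then
$G\in\mathcal L(K)$, a contradiction.

Case 1. $G$ has a nontrivial normal $\ell$-subgroup with $\ell\ne p$.

If $G$ is an $\ell$-group, its maximal subgroups are cyclic, and $G$ is of
type (I). Otherwise its Sylow $\ell$-subgroups are cyclic, so it has a
normal subgroup of order $\ell$. A noncyclic Sylow $p$-subgroup could not
act faithfully on this subgroup, and would produce a proper subgroup
$\Z/p\ell\Z$. Thus all Sylow subgroups are cyclic, and $G$ is metacyclic.

Case 2. The Fitting subgroup $A$ of $G$ is a $p$-group.

If $G=A$, then $G$ is $\Z/p^2\Z$ or is minimal nonabelian of exponent $p$,
which gives type (II). Otherwise the Sylow $p$-subgroups are elementary
abelian. As $A$ contains its centralizer, $G=A\rtimes H$ where $H$ has order
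prime to $p$ and acts faithfully. The group $H$ is cyclic or dihedral. If it
is not cyclic, each of its involutions generates with $A$ a proper subgroup
of the kind (i), and so acts as $-1$. This contradicts faithfulness. Thus $H$
is cyclic. Finally $A$ is noncyclic, since otherwise
$G\subset\F_p\rtimes\F_p^\times$.
\end{proof}

\begin{proof}[\indent Proof of Theorem \ref{t1.2}, given Theorems \ref{t1.4}--\ref{t1.7}]
A group in $\mathcal L(K)$ has a representation of degree two which is
faithful on $\mathbb P^1$, so $\pd_K(G)\le\ed_K(G)\le1$. Any other group
has a critical subgroup $H$, and then $\pd_K(G)\ge\pd_K(H)\ge2$.
\end{proof}

From now on $G$ is critical and we assume that $\pd_K(G)\le1$. Fix $X_i$
and $K_1$ as in Lemma \ref{l2.3}. Each of the remaining theorems is proved
by finding a full $\rho$ with no free point on any $X_i$. An $X_i$ of genus
one is called \emph{special} if no nontrivial element of $G$ acts on it as a
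translation.

\begin{lemma}\label{l4.1}
{\rm (1)} Special curves occur only if $G$ is exceptional. They are then
supersingular elliptic curves with origin fixed by $G$.

{\rm (2)} There are $\rho$ and a finite set of places $S$ with the following
property. If $\rho'$ is conjugate to $\rho$ on $\Gamma_v$ for each $v\in S$,
then $\rho'$ is full and has no point on any non-special $X_i$ of genus
$\le1$.
\end{lemma}

\begin{proof}
(1) The group $G$ acts faithfully on the Jacobian. It is not faithful on the
Lie algebra, since $G\not\subset K^\times$. Hence either $p=2$ and
$G\subset SL_2(\F_3)$, or $p=3$ and $G\subset\Z/3\Z\rtimes\Z/4\Z$. Moreover
$p$ divides $|G|$ and $|G|>p$. So the curve is supersingular, and $G$
contains an exceptional group, hence equals it. The subgroup of order $p$ has
a unique fixed point, which is therefore $G$-fixed and rational.

(2) By Theorem \ref{t1.3}, $G$ is a quotient of a semidirect product of two
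abelian groups. So it is a regular Galois group over $K$
\cite[\S\S16.3--16.4]{FJ}. As $K$ is Hilbertian, a full $\rho$ exists. For
each $g\in G$, put into $S$ a place with $g\in\rho(\Gamma_v\cap\Gamma_{K_1})$
for some choice of $\Gamma_v$. Then $\rho'(\Gamma_{K_1})$ meets every
conjugacy class, so $\rho'$ is full.

We now modify $\rho$ finitely many times by Lemma \ref{l2.2}, each time at a
new good place $v$ which is then added to $S$. If $G=(\Z/\ell\Z)^2$, where
necessarily $\ell\neq p$, take $v$ split in $K_1K_\rho(\zeta_\ell)$ and make
$\rho$ ramified with $\rho(\Gamma_v)=G$. Such a group fixes no point of a
$G$-curve, so Lemma \ref{l2.4} finishes the proof. Assume that $G$ is not of
this form.

If $X_i$ has genus one and is not special, modify along a minimal normal
subgroup consisting of translations, by a class ramified at $v$. Lemma
\ref{l2.4} excludes $X_i$.

Let $X_i$ have genus zero. A nontrivial normal $p$-subgroup would have a
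unique fixed point, and $G$ would lie in the affine group. So $G$ is of type
(I) and preserves a Galois-stable pair of points. Thus $G$ is $\Z/n\Z$ or
$D_n$, with $p\nmid n$ and $\zeta_n+\zeta_n^{-1}\in K$. As $G$ is critical
and is not $(\Z/2\Z)^2$, it is cyclic, $n$ is even and $\zeta_n\notin K$. The
involution of $G$ fixes only the two $G$-fixed points, and $K(\zeta_n)$ is
their field of definition. Choose $v$ with $\zeta_n\notin K_v$ at which $\rho$
is unramified, and modify along the subgroup of order two by a character
ramified at $v$. Lemma \ref{l2.4} excludes $X_i$.
\end{proof}

\section{Proof of Theorem \ref{t1.4}}

Here $K=k(C)$. Take $\rho$ and $S$ from Lemma \ref{l4.1}. It remains to
exclude the curves of genus $\ge1$. Let $J$ be the product of their
Jacobians. Let $A$ be a minimal normal subgroup of $G$, of prime exponent
$\ell$; we allow $\ell=p$. Put $\nu=\sum_{g\in A}g$, and let $J'$ be the
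image of $|A|-\nu$ on $J$. Fix a prime $q\ne p$ and let $V$ be the rational
$q$-adic Tate module of $J'$. Then $\nu V=0$, so $V^A=0$.

At almost all places the $p$-rank of $J$ does not drop, and so reduction is
injective on the torsion of $J(\bar K)$. By Lemma \ref{l2.2} we may assume
that $S$ contains such a good place $v$ with $1\ne\rho(I_v)\subset A$.

Step 1. We construct a family of modifications.

Let $L=K_\rho(\zeta_\ell)$ if $\ell\ne p$, and $L=K_\rho$ otherwise. Choose a
$K$-basis $e_1,\dots,e_n$ of $L$ which vanishes at all places above $S$. Put
$a(u)=1+\sum u_ie_i$ if $\ell\ne p$, and $a(u)=\sum u_ie_i$ if $\ell=p$. Push
the Kummer or Artin--Schreier class of $a(u)$ forward by an embedding
$\Z/\ell\Z\to A$, and let $\alpha_u$ be its corestriction to $K$. This defines
a family $\rho_u=\alpha_u\rho$ over an open set $W\subset\mathbb A^n_K$
containing $k^n$. For $u\in k^n$ the class $\alpha_u$ is trivial on $S$.

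Twisting $J'$ by this family gives an abelian scheme $\mathcal J$ over $W$.
Extend it over an open set $Z\subset\mathbb A^n_k\times C$, and let
$\mathcal V$ be its rational Tate module. By generic base change
\cite[Th\'eor\`eme 1.9]{De}, applied to $\mathcal J[q]$ and then by
d\'evissage, the groups $H^i(Z_{\bar u},\mathcal V)$ form local systems
$\mathcal H^i$ on a dense open set $U\subset\mathbb A^n_k$.

For $u\in U(k)$, the conjugates of $I_v$ act trivially on $V$, and their
images under $\rho_u$ generate $A$. Hence $\mathcal H^0=0$.

Step 2. Let $k'\subset k$ be any finitely generated subfield over which these
data are defined. We claim that $\pi_1(U_{k'})$ fixes no nonzero vector of
$\mathcal H^1$.

In this step we may assume $k=k'$. Since $\mathcal H^0=0$, the
Hochschild--Serre sequence embeds the invariants in $H^1(K(u),\mathcal V)$,
where the $u_i$ are now indeterminates. The $n$ conjugates of $a(u)$ are affine
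coordinates on $\mathbb A^n_L$. Adjoin to $L(u)$ their $\ell$-th roots, or their
$\wp$-preimages if $\ell=p$. The resulting field $E$ is purely transcendental
over $L$. The group $\Gal(E/L(u))$ maps onto $A$, because $A_\rho$ is an
irreducible module. Restriction embeds $H^1(K(u),\mathcal V)$ in the invariants
of this group in $H^1(E,V)$.

Now $H^1(E,V)=H^1(L,V)$. Indeed, a class over $E$ restricts to a
$\Gamma_L$-equivariant homomorphism $\Gamma_{EL^s}\to V$. On the inertia group
of a prime divisor of affine space, this gives an element of $V(-1)$ fixed by an
open subgroup of $\Gamma_L$. That element is zero by Weil's theorem on Frobenius
eigenvalues. So the homomorphism is unramified on affine space, and it vanishes
as $q\ne p$.

The group $\Gal(E/L(u))$ acts on $H^1(L,V)$ through the action of $A$ on $V$.
Since $\nu V=0$, it has no nonzero invariants. The claim follows.

Step 3. We specialize.

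The image of $\pi_1(U)$ on $\mathcal H^1$ is a compact $q$-adic Lie group, so
its Frattini subgroup is open. By Hilbert irreducibility there is $u\in U(k)$
for which $\Gamma_k$ has the same image; this is Serre's argument
\cite[\S10.6]{Se}. A point of $\mathcal J_u(K)$ is defined over some $k'(C)$,
with $k'$ as in Step 2 and $u\in U(k')$. Its Kummer class in
$H^1(Z_{\bar u},\mathcal V)$ is fixed by $\Gamma_k$, hence by the geometric
monodromy group. It is also fixed by $\Gamma_{k'}$, so it is zero by Step 2. As
$\mathcal H^0=0$, the Kummer class over $k'$ is zero too. The group
$\mathcal J_u(k'(C))$ is finitely generated by the Lang--N\'eron Theorem, so the
point is torsion. Thus $\mathcal J_u(K)$ is a torsion group.

Let $x$ be a $\rho_u$-point on some $X_i$ of genus $\ge1$, and put
$\xi=(|A|-\nu)[x]\in J$. Then $|A|\xi=(|A|-\nu)\xi$ is a $\rho_u$-point of $J'$,
so $\xi$ is torsion. Take $1\ne g\in\rho_u(I_v)$. Since
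$\xi-g\xi=|A|([x]-[gx])$, the class $[x]-[gx]$ is torsion. It reduces to zero at
$v$, so it is zero, and $x=gx$. Thus $x$ is not free. \hfill$\square$

\section{Proof of Theorem \ref{t1.5}}

Let $K$ be global, and let $A$ be a Galois module of prime order $\ell\ne p$. A
\emph{cover} will mean a map $X\to Y=X/A$, where $X$ is an $A$-curve of genus
$\ge2$. Let $B\subset Y(K^s)$ be its branch locus and $b=|B|$. Fix a finite set
$S_X$ of places, containing those above $\ell$ and $\infty$, outside which the
cover has good reduction and $B$ is \'etale.

For $y\in Y(K)\setminus B$, let $\alpha_y\in H^1(K,A)$ be the class of the fibre.
At a place $\fP$ of $K^s$ outside $S_X$, the intersection multiplicity
$(y\cdot Q)_\fP$ is nonzero for at most one $Q\in B$. The class $\alpha_y$ is
ramified there exactly when one of these multiplicities is prime to $\ell$. The
\emph{support} of $y$ is the Galois-stable set of those $Q$ for which
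$\ell\nmid(y\cdot Q)_\fP$ at some such $\fP$. A subset $B'\subset B$ is
\emph{small} if $|B'|=1$ or $|B'|=\ell=2$.

\begin{lemma}\label{l6.1}
Let $B'\subset B$ be nonempty and Galois-stable. The points $y$ with support in
$B'$ lift to $K$-points on finitely many curves $Y'$. Each $Y'$ is a form of the
maximal abelian covering of $Y_{K^s}$ of exponent $\ell$ unramified outside
$B\setminus B'$. The pull-back of $X$ to $Y'$ is again a cover.
\end{lemma}

\begin{proof}
This is the Chevalley--Weil argument. If there is such a point $y$, the covering
descends to a torsor over $K$ under a finite module $M$ killed by $\ell$. The
fibres over the points in question are unramified outside a fixed finite set of
places, so they give finitely many classes in $H^1(K,M)$. Twist by these classes.
The normalized pull-back of $X$ is ramified above $B'$, so it is geometrically
connected, and it dominates $X$.
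\end{proof}

\begin{lemma}\label{l6.2}
Given finitely many covers, there are a sparse set $\mathcal E$ and a finite set
$\mathcal C$ of covers with $b<\ell^{b-2}$ such that the following holds. Every
fibre class $\alpha_y\notin\mathcal E$ of the given covers equals $\alpha_{y'}$
for a cover in $\mathcal C$ and a point $y'$ whose support is not small.
\end{lemma}

\begin{proof}
If $Y$ has genus $\ge2$, use Lemma \ref{l3.3}. If $Y$ has genus one and $b\ge5$,
put the cover in $\mathcal C$ and apply Lemma \ref{l6.1} to each small $B'$. The
curves $Y'$ have genus $\ge2$. If $Y$ has genus one and $b\le4$, apply Lemma
\ref{l6.1} with $B'=B$. This gives the previous case, since $\ell^2b\ge8$.

Let $Y$ have genus zero. By the Riemann--Hurwitz formula, $b\ge6$, $b\ge4$ or
$b\ge3$ according as $\ell=2$, $\ell=3$ or $\ell\ge5$. So $b<\ell^{b-2}$. Put the
cover in $\mathcal C$ and apply Lemma \ref{l6.1} to each small $B'$. Then $Y'$ has
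positive genus unless $\ell\ge5$ and $b=3$. In that case the new cover has $\ell$
branch points, and one more step gives positive genus.
\end{proof}

Let $L/K$ be a finite Galois extension which splits $A$ and contains $\zeta_\ell$.
Put $\Gamma=\Gal(L/K)$, and let $\chi:\Gamma\to\F_\ell^\times$ be the cyclotomic
character. Over $L$ identify $A$, $\mu_\ell$ and $\F_\ell$. Let $S$ be a nonempty
finite set of places, containing those above $\ell$ and $\infty$ and those ramified
in $L$, such that $\mathcal O_{L,S}$ is principal.

We consider primes $\fP_i=(\pi_i)$ of $\mathcal O_{L,S}$ which lie over distinct,
completely split primes of $K$. Let $s_{ij}(\sigma)\in\F_\ell$ be the $\ell$-th
power residue symbol of $\sigma\pi_i$ at $\fP_j$, with $s_{jj}(1)=0$. If $i\ne j$
and one of $\pi_i,\pi_j$ is a local $\ell$-th power above $S$, the reciprocity law
gives
\begin{equation}\label{e6.1}
s_{ij}(\sigma)=\chi(\sigma)\,s_{ji}(\sigma^{-1}).
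\end{equation}
The functions $s_{jj}$ are spins in the sense of \cite{FIMR}. We cannot prescribe
them, but we can hold them fixed.

\begin{lemma}\label{l6.3}
Let $\mathcal E$ be sparse and $I=\{1,\dots,r\}$. Let primes $\fP_t=(\pi_t)$ be given
for $t$ in a finite set $T$, possibly empty, together with functions
$s_{tj}:\Gamma\to\F_\ell$ for $t\in T$, $j\in I$. Then there are functions $s_{jj}$
$(j\in I)$ with the following property. For every array of functions
$(s_{ij})_{i<j\in I}$ there are primes $\fP_j=(\pi_j)$, $j\in I$, having all these
symbols, such that

{\rm (1)} $\pi_j$ is a local $\ell$-th power above $S$, and all $S$-units are
$\ell$-th powers modulo $\fP_j$;

{\rm (2)} $\sum_{j\in I}\cores_{L/K}(\pi_j)\notin\mathcal E$.
\end{lemma}

\begin{proof}
Let $L_S$ be generated over $L$ by the $\ell$-th roots of the $S$-units. It is the
maximal abelian extension of exponent $\ell$ unramified outside $S$. By class field
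theory, a prime which splits in $L_S$ has a generator satisfying (1).

A \emph{configuration} is a finite set, divided into parts indexed by $I$, with a
function $s_{xy}$ for each pair of distinct elements. These functions are to satisfy
(\ref{e6.1}) and to vanish within each part. Every configuration is realized by primes
satisfying (1), those in part $j$ having the symbols $s_{tj}$. Indeed, choose the primes
one at a time. The conjugates of the earlier generators are independent modulo
$S$-units and $\ell$-th powers, so Chebotarev's Theorem gives a set of choices of
positive Dirichlet density. Omitting a set of density zero at each step, we can ensure
that no nonempty sum of the classes $\cores(\pi_x)$ lies in $\mathcal E$.

We now use an amalgamation from Ramsey theory (compare \cite{NR}). Let $H_0$ be the
disjoint union of all the arrays, with unspecified functions set to zero. Suppose that
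the $j$-th part of $H_{j-1}$ has $e$ elements. To form $H_j$, take a set of
$e\ell^{|\Gamma|}$ elements as its $j$-th part. Attach a copy of $H_{j-1}$ along each
$e$-element subset, the copies being otherwise disjoint.

Realize $H_r$ by primes. By the pigeonhole principle it contains a copy of $H_{r-1}$
whose $r$-th part has constant spin. Continuing, we reach a copy of $H_0$ in which every
part has constant spin.
\end{proof}

\begin{prop}\label{p6.4}
Given finitely many covers and finitely many places, there is a class
$\alpha\in H^1(K,A)$ which is trivial at these places and is not of the form
$\alpha_y$ for any of the covers.
\end{prop}

\begin{proof}
Step 1. Take $\mathcal E$ and $\mathcal C$ from Lemma \ref{l6.2}. For a cover in
$\mathcal C$, every function $c:B\to\F_\ell$ with sum zero is the residue function of a
class $[c]\in H^1((Y\setminus B)_{K^s},\mu_\ell)$, and $[c]$ extends over the zeros of
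$c$. Choose $L$ so that the points of $B$ and the classes $[c]$ are defined over $L$.
Choose $S$ to contain the given places, all the sets $S_X$, and the places of bad
reduction of the $[c]$. Then for $\fP$ outside $S$,
\begin{equation}\label{e6.2}
v_\fP([c](y))\equiv\sum_{Q\in B}c(Q)\,(y\cdot Q)_\fP\pmod\ell .
\end{equation}
The same formula holds for $\alpha_y$, with a residue function $e$ which vanishes
nowhere on $B$.

Apply Lemma \ref{l6.3} with $T$ empty and $r$ large. Choose the array uniformly at
random, and put $\alpha=\sum\cores(\pi_j)$. This class is trivial on $S$ and is not in
$\mathcal E$. It has valuation $1$ at each $\fP_j$, and is unramified away from their
conjugates.

Step 2. Suppose that $\alpha=\alpha_y$ for a cover in $\mathcal C$, where the support
$B'$ of $y$ is not small. At $\fP_i$ the point $y$ meets some $P_i\in B$ with
multiplicity $n_i\equiv e(P_i)^{-1}$. At $\sigma\fP_i$ it meets $\sigma P_i$ with the
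same multiplicity. All other multiplicities outside $S_X$ are divisible by $\ell$. So
$B'$ is the union of the orbits of the $P_i$. By (\ref{e6.2}), up to $S$-units and
$\ell$-th powers,
\[
[c](y)=\prod_{i,\sigma}(\sigma\pi_i)^{n_ic(\sigma P_i)} .
\]
If $c(P_j)=0$, then $[c](y)$ has the same reduction at $\fP_j$ as $[c](P_j)$, which is
the class of an $S$-unit. Hence
\begin{equation}\label{e6.3}
\sum_{i,\sigma}n_i\,c(\sigma P_i)\,s_{ij}(\sigma)=0
\qquad\mbox{whenever } c(P_j)=0 .
\end{equation}

Step 3. Fix $(P_1,\dots,P_r)$. The functions $c$ allowed in (\ref{e6.3}) restrict on
$B'$ to a space of dimension $d$, where $d=b-2$ if $B'=B$, and $d=|B'|-1$ otherwise.
In both cases $|B'|<\ell^d$.

Choose $R\subset I$ with $|R|\le b$ so that the orbits of the $P_i$, $i\in R$, cover
$B'$. Condition on all the symbols except those linking $R$ with $I\setminus R$. The
values $s_{ij}(\sigma)$ with $i\in R$, $j\notin R$ remain independent and uniform. For
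each $j\notin R$, (\ref{e6.3}) is an affine system of rank $d$ in those with second
index $j$. So (\ref{e6.3}) holds with probability at most $\ell^{-d(r-b)}$.

There are at most $|B'|^r$ sequences $(P_i)$ for a given $B'$. The total probability
therefore tends to zero as $r\to\infty$, and some array gives the required class.
\end{proof}

\begin{proof}[\indent Proof of Theorem \ref{t1.5}]
Take $\rho$ and $S$ from Lemma \ref{l4.1}, and a normal subgroup $A$ of order
$\ell\ne p$. There are no special curves. Apply Proposition \ref{p6.4} to $A_\rho$ and
the twists $(X_i)_\rho$ of genus $\ge2$. Then $\alpha\rho$ is full and has no free point
on any $X_i$.
\end{proof}

\section{Proof of Theorem \ref{t1.6}}

In this section $K$ is a global field of characteristic $p>0$. We will modify $\rho$ by
an Artin--Schreier class with one simple pole. The point of the next lemma is that such a
pole often contributes nothing to $\delta(x)$.

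Let $A$ be an elementary abelian $p$-group of order $q$, and let
$F=\overline{\F}_p((\pi))$. Call $b\in A\otimes\overline{\F}_p$ \emph{nondegenerate} if
it lies in $A'\otimes\overline{\F}_p$ for no proper subgroup $A'$. For such $b$, the
equation $\wp(z)=bt$ defines a connected $A$-covering of the $t$-line. It is ramified
only at infinity, where each nontrivial character has conductor $2$. So it has genus
zero, and it has a coordinate $u$ on which $A$ acts by translations. Moreover $t$ is a
polynomial of degree $q$ in $u$, with constant nonzero derivative. Putting $t=1/\pi$, we
see that the class $b/\pi\in H^1(F,A)$ defines the extension
$M=\overline{\F}_p((1/u))$ of $F$.

\begin{lemma}\label{l7.1}
Let $w$ be the normalized valuation of $M$. Suppose that $w(z)>0$, and that $gz-z$ lies
in the ideal $(\pi^2,\pi z,z^3)$ for all $g\in A$. Then $dz/d\pi$ is integral.
\end{lemma}

\begin{proof}
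The decomposition of $M$ as the sum of $\overline{\F}_p[u]$ and the maximal ideal is
$A$-stable. If $w(z)<q$, then $w(gz-z)>2w(z)$. So the polynomial part of $1/z$ is
invariant, and its degree $w(z)$ is divisible by $q$. This is absurd.

Thus $w(z)\ge q$. Put $y=z/\pi^2$, so that $gy-y$ is integral. The polynomial part $f$ of
$y$ has degree $\le q$, and $gf-f$ is constant. Hence $df/du$ is invariant of degree
$<q$, so it is constant, and $dy/du$ is integral. Since $\pi^2\,du/d\pi$ is constant,
\[
\frac{dz}{d\pi}=2\pi y+\pi^2\frac{du}{d\pi}\cdot\frac{dy}{du}
\]
is integral.
\end{proof}

If $G$ is of type (II), let $A$ be its Frattini subgroup and choose $h\notin A$. If $G$
is of type (III), let $A$ and $h$ be as in Theorem \ref{t1.3}. The group $\Z/4\Z$ is
allowed in the next proposition.

\begin{prop}\label{p7.2}
Let $\rho$ be full and $S$ finite. There are a place $v\notin S$ and a class
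$\alpha\in H^1(K,A_\rho)$ such that $\alpha\rho$ has no free point on any $X_i$ of genus
$\ge2$. The class $\alpha$ is trivial on $S$, is unramified away from $v$, and has the
form $b/\pi$ on $I_v$.
\end{prop}

\begin{proof}
Step 1. Consider the curves $X_i/A'$ of genus $\ge2$, where $A'\subsetneq A$ is normal in
$G$, and all their descendants. This is a finite family. Enlarge $S$ so that it is
nonempty and contains the ramification of $\rho$, the poles of $\partial$, and the places
which are not good for this family. We also require good reduction outside $S$ for the
finitely many rational functions named below, which depend only on the family.

Choose $v\notin S$, split completely in $K_1$, with Frobenius element $h$ under $\rho$.
Let $\kappa$ be its residue field, and suppose that $D=\log|\kappa|$ is large. All implied
constants will be independent of $v$.

Put $d=\dim_{\F_p}A$. Consider the elements $e\in(A_\rho\otimes K_\rho)^{\Gamma_K}$ which
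vanish above $S$, have at most simple poles above $v$, and are regular elsewhere. They are
the sections of a fixed vector bundle of rank $d$ twisted by $v$. By Riemann--Roch there
are $\gg|\kappa|^d$ of them. The Artin--Schreier class of $e$ is trivial on $S$ and
unramified away from $v$. On $I_v$ it equals $b/\pi$, where $b$ is the leading coefficient
of $e$. The class determines $b$, and $b$ determines $e$.

The coefficients $b$ lie in a $\kappa$-form of $A\otimes\overline{\F}_p$, so only
$O(|\kappa|^{d-1})$ of them are degenerate. We thus have $\gg\exp(D)$ classes $\alpha$
with $b$ nondegenerate. Their discriminants have degree $O(D)$. It suffices to show that
at most $\exp(o(D))$ of them give a free point $x$ on a given $X=X_i$.

Step 2. By Lemma \ref{l3.3} we may assume that $X/A$ has genus zero. By Lemma \ref{l2.4},
$x$ has the same reduction at $v$ as a point $P$ fixed by $\langle A,h\rangle$. In fact
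$P$ is fixed by $G$. For type (III) this is clear. For type (II), the $p$-group $G/A$ has
only one non-free point on the line $X/A$, and $P$ is the only point above it.

The free point $x$ is ramified at $v$. So, for large $D$, Lemma \ref{l3.2} allows us to
pass to a descendant on which (\ref{e3.1}) holds. This does not change genera, stabilizers
or ramification filtrations. Let $\zeta$ be an \'etale coordinate on the model, vanishing at
the reduction of $x$, and put $z=\zeta(x)$. We claim that
\begin{equation}\label{e7.1}
\partial z\mbox{ is not integral at }v.
\end{equation}
Otherwise no place above $v$ contributes to $\delta(x)$, since the conjugates of $x$ are
its $G$-translates. The other places outside $S$ do not contribute, and the local extensions
at $S$ are fixed. So $x$ has bounded height and bounded degree. It then lies in a finite
set independent of $v$, and cannot be ramified at $v$ when $D$ is large.

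The claim applies equally to the image of $x$ on a curve $X/A'$ of genus $\ge2$.

Step 3. Let $G$ be of type (II). It acts on the completed local ring
$\overline{\F}_p[[\pi,\zeta]]$ of the model, and
\[
g\zeta\equiv\zeta+a(g)\pi+\varepsilon(g)\zeta^2\pmod{(\pi^2,\pi\zeta,\zeta^3)}.
\]
Both $a$ and $\varepsilon$ are homomorphisms $G\to\overline{\F}_p$, so they vanish on $A$.
Lemma \ref{l7.1} now contradicts (\ref{e7.1}).

Step 4. Let $G$ be of type (III). The point $P$ is separable over $K$, being fixed by the
tame automorphism $h$. So it is $K_1$-rational, and we take for $\zeta$ a uniformizer at
$P$. For $g\in A$ write $g\zeta=\zeta+\varepsilon(g)\zeta^2+\cdots$.

Suppose that $\ker\varepsilon\ne1$, and choose an $h$-stable complement $A'$ to it in $A$.
The upper numbering is compatible with quotients. Hence, at the image of $P$ on $X/A'$, the
group $A/A'$ equals its second ramification group. This cannot happen on a curve of genus
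zero. If $X/A'$ had genus one, then $G/A'$ would be a group of automorphisms of an elliptic
curve, of order divisible by $p$ and by another prime. So $p\in\{2,3\}$, and
$G/A'\cong\ker\varepsilon\rtimes\langle h\rangle$ would contain $\Z/6\Z$. This is impossible
since $G$ is critical.

Thus $X/A'$ has genus $\ge2$. On it and its descendants, a uniformizer satisfies
$g\zeta-\zeta\in(\zeta^3)$ for $g\in A/A'$. Again Lemma \ref{l7.1} contradicts (\ref{e7.1}).

Step 5. It remains to treat the case where $\varepsilon$ is injective. Let $n$ be the order
of $h$. On $\varepsilon(A)$ it acts as multiplication by a primitive $n$-th root of unity. If
$\zeta_n\in K$, then $G$ embeds in the affine group of $K$. So $\zeta_n\notin K$, and $P$ has
a Galois conjugate $P'\ne P$. Choose an $A$-invariant function $t\in K_1(X)$ with divisor
$q(P)-q(P')$. It is a coordinate on $X/A$.

The value $f=t(x)$ lies in $L=K_1K_\rho$, has height $O(D)$, and determines $\alpha$. Its
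valuations outside $S\cup\{v\}$ are divisible by $q$. Hence $f$ lies in $O(1)$ classes modulo
$p$-th powers, and $\omega=\partial f/f$ takes $O(1)$ values. Fix one of them.

Write $t=\eta\zeta^q$, where $\eta$ is a unit at $P$. The different of $X\to X/A$ at $P$ has
exponent $2q-2$, so $d\eta/d\zeta$ has a zero of order $q-2>0$. The chain rule gives
\[
\omega=r_0(x)+r_1(x)\,\partial z ,
\]
where $r_0$ and $r_1\neq0$ are fixed rational functions, regular at $P$, and $r_1(P)=0$. At a
zero of $f$ outside $S\cup\{v\}$, the point $x$ reduces to $P$ and $\partial z$ is integral.

If $\omega\ne r_0(P)$, every such zero is a zero of $\omega-r_0(P)$. This element has height
$O(D)$, so it has $O(D/\log D)$ distinct zeros. If $\omega=r_0(P)$, then $\partial z=r(x)$ for
the fixed function $r=(r_0(P)-r_0)/r_1$. By (\ref{e7.1}), $r$ has a pole at $P$. So in this
case $f$ has no zero outside $S\cup\{v\}$.

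Outside $S$, the poles of $f$ are Galois conjugates of its zeros. Therefore the divisor of $f$
is supported on a set of $O(D/\log D)$ places determined by $\omega$. The absolute values of
its coefficients have sum $O(D)$. There are $\exp(o(D))$ such divisors, as required.
\end{proof}

Theorem \ref{t1.6} follows from Lemma \ref{l4.1} and Proposition \ref{p7.2}.

\section{Proof of Theorem \ref{t1.7}}

An exceptional group does not embed in $PGL_2(\bar K)$, so no $X_i$ has genus zero. We will
choose $\rho$ with $\rho(I_{v_0})=G$ at a good place $v_0$. Such a $\rho$ is full, and by Lemma
\ref{l2.4} it has no point on the non-special curves of genus one.

\begin{proof}[\indent Proof for $G=\Z/4\Z$]
Step 1. Let $E$ be the curve $y^2+y=x^3+x^2$ over $\F_2$, with $G$ generated by
$(x,y)\mapsto(x+1,y+x)$. The elements of order four in $SL_2(\F_3)$ are conjugate, and each
generates its centralizer. So every special $X_i$ is the twist of $E$ by a homomorphism
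$\rho_i:\Gamma_K\to G$.

A homomorphism $\Gamma_K\to G$ is given by equations $\wp(\mu)=a$, $\wp(\nu)=a\mu+b$ with
$a,b\in K$. In the coordinates $X=x+\mu$, $Y=y+\mu X+\nu$, the corresponding twist of $E$ is
\begin{equation}\label{e8.1}
Y^2+Y=X^3+X^2+a(X^2+X)+b .
\end{equation}
Attach to a point the exact differential $\xi=dx=d(X+a)$, with $\xi=0$ at the origin. This map
is additive, since $dx$ is invariant. If $\xi=0$, the point is the Frobenius image of another
point of the same twist. So if $\xi=0$ for all $K$-points, these points all lie in
$E(\overline{\F}_2)$. None of them is then free, provided the twist is ramified somewhere.

Choose $\rho_0$ with $\rho_0(I_{v_0})=G$, and let $(a_i,b_i)$ represent $\rho_0\rho_i$. Let $S$
contain $v_0$ and the poles of all $a_i,b_i$. A modification along the subgroup of order two
replaces each $b_i$ by $b_i+\beta$, and keeps the inertia group at $v_0$. We will choose
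$\beta\in K$ with a pole of order $n$ at each place of $S$, where $n$ is large and prime to $6$.

Step 2. We study local points. Write an exact differential at a place $v$ as
$\xi=d\sum_{j\ \rm odd}f_j\pi^j$, and call the least $j$ with $f_j\ne0$ its \emph{order}.
Differentiating (\ref{e8.1}) gives
\begin{equation}\label{e8.2}
(X^2+a)\,\xi=dY+(X+a)\,da+db .
\end{equation}

(a) Let $v\in S$. By (\ref{e8.1}), $X$ and $Y$ have poles of orders $2e$ and $3e$ with $6e>n$.
If $3e<n$, then $db$ dominates in (\ref{e8.2}), and $\xi$ has order $4e-n$. If $3e>n$, its order
is at least $e$. So the order exceeds $-n/3$, and it is $\equiv-n\pmod4$ if it is less than $n/3$.

(b) If $a$ is regular at $v$ and $b$ has at most a simple pole, then $\xi$ is regular. Indeed, a
pole of $X$ has even order $2e$, and then $\xi$ has order $\ge e$ by (\ref{e8.2}).

(c) Put $\F=\F_4\cap K$. Call $v\notin S$ \emph{auxiliary} if its residue field $\kappa$ has odd
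degree over $\F_2$ when $\F=\F_2$. When $\F=\F_4$, require instead that $[\kappa:\F_4]$ is even
and that $a_i\in\wp(K_v)$ for all $i$. There are infinitely many auxiliary places.

Suppose that $b$ has polar part $c^3\pi^{-3}+c'\pi^{-1}$ at such a place, with $c\ne0$. Locally we
may take $a\in\kappa$, without changing this polar part. If $X$ has a pole of even order, $\xi$ is
regular as in (b). Otherwise $X=\theta c/\pi+X_0+X_1\pi+\cdots$ with $\theta\in\F^\times$. The right
side of (\ref{e8.1}) has the polar part of an element of $\wp(K_v)$ exactly when
\[
\theta cX_1+c'/(\theta c)=X_0^2+\sqrt{X_0}+a+\sqrt a+1 .
\]
Such points exist: solve this equation for $X_1$, and adjust the constant term of (\ref{e8.1}) by
the next coefficient of $X$. Taking the trace to $\F$, we find that
\begin{equation}\label{e8.3}
\xi=d(\theta c/\pi+f_1\pi+\cdots),\qquad \theta\in\F,\qquad
\varphi(\xi):=\Tr_{\kappa/\F}(cf_1)=\gamma\theta .
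\end{equation}
Here $\gamma=\Tr_{\kappa/\F}(1+c'/c)$, which can be given any value by the choice of $c'$. By
additivity, (\ref{e8.3}) holds for the points with $\theta=0$ too.

Step 3. For $v\in S$, let $H_v$ be the space of local exact differentials of order $>-n/3$ modulo
those of order $>n/3$. The space $H=\bigoplus H_v$ has the nondegenerate alternating form
\[
\langle df,dg\rangle=\sum_{v\in S}\Tr_{\kappa(v)/\F}\Res_v(f\,dg).
\]
The terms with $j\equiv n\pmod4$ span a maximal isotropic subspace $\Lambda$. By (a), if the
differential of a point has its image in $\Lambda$, this image is zero.

Let $\Lambda_0$ be the space of global exact differentials which are regular outside $S$ and have
order $>-n/3$ on $S$. It injects in $H$ because $n$ is large, and it is isotropic by the residue
theorem. The sheaf $\mathcal O/\mathcal O^2$ of locally exact regular differentials has Euler
characteristic zero. So the sheaf defining $\Lambda_0$ has Euler characteristic $\frac12\dim H$.
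Hence $\Lambda_0$ is maximal isotropic, and this sheaf has $H^1=0$.

Choose $u_1,\dots,u_r\in\Lambda$ forming a basis modulo $\Lambda\cap\Lambda_0$. We choose auxiliary
places $v_j$, coefficients $c_j$ with their functionals $\varphi_j$, and global exact differentials
$\xi_j$ inductively. If $v_j$ has large degree, evaluation at $v_j$ is injective on the span of
$\Lambda_0,\xi_1,\dots,\xi_{j-1}$. So there is $c_j\ne0$ with
\[
\varphi_j=\langle u_j,\cdot\rangle\ \mbox{ on }\Lambda_0,\qquad
\varphi_j(\xi_k)=0\ \mbox{ for }k<j .
\]
Since $H^1=0$, there is $\xi_j$ with polar part $d(c_j/\pi)$ at $v_j$ which satisfies the conditions
defining $\Lambda_0$ at all other places. By the residue theorem,
$\langle\xi_j,\cdot\rangle=\varphi_j$ on $\Lambda_0$. After adding an element of $\Lambda_0$, we may
therefore assume that $\xi_j$ has image $u_j$. For $j\ne k$ the residue theorem also gives
$\varphi_j(\xi_k)+\varphi_k(\xi_j)=\langle u_j,u_k\rangle=0$. Thus $\varphi_j(\xi_k)=0$ for all
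$j\ne k$. Choose $c'_j$ so that $\gamma_j=\varphi_j(\xi_j)$.

Step 4. By Riemann--Roch there is $\beta$ with these polar parts at the $v_j$, with poles of order
$n$ on $S$, and with no other pole. Let $\rho$ be the resulting modification of $\rho_0$.

The differential of a $\rho$-point on a special curve has the form $\xi=\xi_0+\sum\theta_j\xi_j$
with $\xi_0\in\Lambda_0$ and $\theta_j\in\F$. By (\ref{e8.3}), $\langle u_j,\xi_0\rangle=0$ for all
$j$, so $\xi_0\in\Lambda\cap\Lambda_0$. The image $\xi_0+\sum\theta_ju_j$ of $\xi$ lies in $\Lambda$,
and hence is zero. This forces $\xi=0$. So the special curves have no free $\rho$-point.

Finally apply Proposition \ref{p7.2} with the set $S\cup\{v_1,\dots,v_r\}$. This excludes the curves
of genus $\ge2$. By (b), the new ramified place does not affect the preceding argument.
\end{proof}

\begin{proof}[\indent Proof for $G=\Z/6\Z$]
Write $G=A\times A'$ with $|A|=\ell=6/p$ and $|A'|=p$. If no curve is special, the proof of Theorem
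\ref{t1.5} applies. Otherwise $\zeta_\ell\in K$, since $A$ acts faithfully on a tangent line.

Step 1. Let $g$ generate $A$, and put $\lambda=1-g$. On a special curve $E$, the kernel
$M=E[\lambda]$ is a line over $\F=\Z[\zeta_6]/\lambda$. Here $\F=\F_4$ if $\ell=2$, and $\F=\F_3$ if
$\ell=3$. The group $A$ acts trivially on $M$, and $A'$ acts faithfully. Enlarge $K_1$ to split all
the groups $E[\lambda^2]$.

Choose the $A$-component of $\rho_0$ ramified at a good place $v_0$. Let $S_0$ contain its ramified
places and all places which are not good. Choose the $A'$-component so that, at each $v\in S_0$, it is
ramified and nontrivial on $\Gamma_v\cap\Gamma_{K_1}$. Add its other ramified places to $S_0$. After
twisting by $\rho_0$, each $M$ is given by a character $\theta:\Gamma_K\to\F^\times$ which is nontrivial
at every $v\in S_0$. The module $M$ is self-dual. By the local Euler characteristic formula,
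$H^1(K_v,M)=0$ whenever $\theta$ is nontrivial on $\Gamma_v$.

We use the notation of Section 6 with $L=K_1K_{\rho_0}$ and $S\supset S_0$. As $A'$ is central in
$\Gamma=\Gal(K_1/K)\times G$, we have $H^1(\Gamma,M)=0$. So each of the finitely many nonzero classes in
the groups $H^1(K,M)$ which are unramified outside $S_0$ is nonzero at infinitely many primes split in
$L$. For each class, choose $\ell$ such primes $\fP_t=(\pi_t)$ whose generators have the same local
classes above $S$. Let $T$ index all the chosen primes. Then $\sum_T\cores(\pi_t)$ is trivial on $S$.

Let $\Xi\subset H^1(K,M)$ be the space of classes unramified outside $S_0\cup T$. Its dual Selmer group
is zero by the choice of $T$. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} gives
$\dim_\F\Xi=|T|$.

Step 2. Take $r$ large and an injection $t\mapsto t'$ of $T$ into $I$. Prescribe $s_{tj}(\sigma)=1$ if
$(j,\sigma)=(t',1)$, and $s_{tj}(\sigma)=0$ otherwise. Apply Lemma \ref{l6.3} to a random array, and put
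\[
\alpha=\sum_{i\in T\cup I}\cores(\pi_i),\qquad\rho=\alpha\rho_0 .
\]
Let $\Sigma_\theta$ be the $\F$-space of classes $\xi\in H^1(K,M)$ which are unramified outside
$S_0\cup T\cup I$, and which factor through $\alpha$ on $\Gamma_v$ for each $v$ in $T\cup I$.

The Kummer map embeds $E_\rho(K)/\lambda$ in $\Sigma_\theta$. Indeed, at a place of $T\cup I$, the group
$E_\rho(K_v)/\lambda$ is generated by the $\ell$-primary torsion. This torsion is $M$, because inertia acts
through $A$. Its preimages under $\lambda$ are rational over the extension defined by $\alpha$.

Write $\xi=\xi_0+\sum_{i\in I}\cores(\pi_i\otimes x_i)$ with $\xi_0\in\Xi$ and $x_i\in\F$. For $t\in T$,
let $x_t$ be the valuation of $\xi_0$ at $\fP_t$. Let $\phi_j$ be a Frobenius element at $\fP_j$ which
fixes $\pi_j^{1/\ell}$. The condition at $j\in T\cup I$ is
\[
\xi(\phi_j)=\alpha(\phi_j)\,x_j .
\]
For $j=t\in T$, it expresses $x_{t'}$ as a linear function of $\xi_0$ which is independent of the array.
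These conditions leave an $r$-dimensional space of candidates $(\xi_0,(x_i)_{i\in I})$. For $j\in I$ the
condition has the form
\begin{equation}\label{e8.4}
\sum_{i\in I\setminus\{j\}}m_{ij}x_i=c_j,\qquad m_{ij}=\sum_\sigma s_{ij}(\sigma)\theta(\sigma).
\end{equation}
Here $c_j$ depends only on the candidate and on the sums $\sum_\sigma s_{ij}(\sigma)$. By (\ref{e6.1}),
$m_{ji}=\overline{m}_{ij}$, where the bar is conjugation on $\F_4$ and the identity on $\F_3$.

Step 3. Take one $\theta$ for each isomorphism class of modules $M$, and condition on the sums
$\sum_\sigma s_{ij}(\sigma)$. By the Chinese Remainder Theorem in $\F_\ell[\Gamma]$, the $m_{ij}$ for $i<j$
and for all $\theta$ are then independent and uniform.

If $x_i=0$ for all $i\in I$, the condition at $t'$ gives $x_t=0$, and the condition at $t$ gives
$\xi_0(\phi_t)=0$. Then $\xi=0$ by the choice of $T$.

If some $x_k\ne0$ with $k\in I$, the variables $m_{kj}$ make the left sides of (\ref{e8.4}) for $j\ne k$
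independent and uniform. So the $O(r^2)$ candidates with one or two nonzero $x_i$ contribute $o(1)$ to the
expected size of $\Sigma_\theta$.

Suppose that three of the $x_i$ are nonzero. After rescaling, the three variables linking them enter the
three corresponding equations through the map
\[
(a,b,c)\mapsto(a+b,\ \bar a+c,\ \bar b+\bar c).
\]
Its kernel has order $|\F|-2$. So such a candidate satisfies (\ref{e8.4}) with probability at most
$(|\F|-2)|\F|^{-r}$.

The expected number of nonzero elements of $\Sigma_\theta$ is thus at most $|\F|-2+o(1)$. A nonzero space
has at least $|\F|-1$ of them, so $\Sigma_\theta=0$ with positive probability. By independence, some array
makes all the $\Sigma_\theta$ zero. Fix the corresponding $\rho$. Each $E_\rho(K)$ is now finite. Torsion
points of $E$ are unramified at $v_0$, so no special curve has a free $\rho$-point.

Step 4. It remains to exclude the curves $X=(X_i)_\rho$ of genus $\ge2$. Enlarge $S$ to contain $T\cup I$ and
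the sets $S_X$, and to make $\mathcal O_{K,S}$ principal. Consider the places outside $S$ which split in $K_1$
and whose Frobenius element has nontrivial $A'$-component. They have positive density. Take quotients of
their generators which have the same local classes on $S$. We obtain a set of classes $\alpha'\in H^1(K,A)$
which is not sparse; each $\alpha'$ is trivial on $S$ and is ramified at exactly two such places. There
$H^1(K_v,M)=0$, so the conclusion of Step 3 holds for $\alpha'\rho$.

If $Y=X/A$ has positive genus, only a sparse set of the $\alpha'$ give a free point on $X$, by Lemma
\ref{l3.3}. If $Y$ has genus zero, $A'$ has a unique fixed point $P$ on $Y$. By Lemma \ref{l2.4}, a point $y$
with $\alpha_y=\alpha'$ has support $\{P\}$. By Lemma \ref{l6.1} it lifts to one of finitely many curves $Y'$.
These have positive genus since $\ell\le3$, as in the proof of Lemma \ref{l6.2}, and Lemma \ref{l3.3} applies
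again. Hence some $\alpha'\rho$ has no free point on any $X_i$.
\end{proof}

\end{document}
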